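\documentclass[a4paper,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,cite,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{Rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\title[Type II blow-up for energy critical wave equations]{Universality of type II blow-up for the energy critical damped and undamped wave equations in the radial case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider radial solutions of the focusing energy-critical wave equation, with or without damping, in dimensions $D\ge7$. By soliton resolution, a solution that blows up at a finite time $T$ with bounded energy norm splits into finitely many rescaled ground states and a radiation term. We determine the signs, the scales and the singularity of the radiation for all such solutions with data in $H^{3/2}\times H^{1/2}$. All the bubbles have the same sign, and the $j$-th scale is asymptotic to $c_j(T-t)|\log(T-t)|^{-a_j}$, with explicit constants that depend only on $D$ and $j$. The radiation has an explicit logarithmic singularity at the origin. The proof combines a smoothing estimate near multi-bubbles with a reflection of the outermost bubble in the light cone.
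\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setting of the problem}
This paper concerns radial solutions of
\begin{equation}\label{NLW}
u_{tt}-\Delta u+\alpha u_t=f(u),\qquad f(u)=|u|^{\frac4{D-2}}u,\qquad (t,x)\in[0,T)\times\R^D,
\end{equation}
where $D\ge7$. The constant $\alpha\ge0$ is arbitrary, so the undamped equation is included. We write
\[
r=|x|,\qquad p=\frac{D-2}2\ge\frac52,\qquad \gamma=D(D-2),\qquad \phi_\lambda=\lambda^{-p}\phi(\cdot/\lambda),\qquad \Lambda=r\partial_r+p .
\]
The Cauchy problem is locally well posed in $H^1\times L^2$, and solutions belong to $L^{2(D+1)/(D-2)}_{t,x}$ on compact time intervals \cite{BCLPZ,IW}. The ground state is $W=(1+r^2/\gamma)^{-p}$. The local energy norm is
\[
\|(v_0,v_1)\|_{\cE(a,b)}^2=\int_{a<r<b}\Big(v_1^2+|\nabla v_0|^2+\frac{v_0^2}{r^2}\Big)dx,\qquad \cE=\cE(0,\infty).
\]

A \emph{type II blow-up solution} is a solution whose maximal time $T$ is finite and whose $\cE$ norm stays bounded. Soliton resolution for such radial solutions is due to Jendrej and Lawrie \cite{JL} for $\alpha=0$ and to Gu and Zhao \cite{GZ} for $\alpha>0$. It provides $N\ge1$, signs $\iota_j$, continuous scales $\lambda_j(t)$ and a radiation term $\boldsymbol u^*=(u_0^*,u_1^*)\in\cE$ such that, as $t\to T$,
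\begin{equation}\label{res}
\Big\|(u,u_t)(t)-\sum_{j=1}^N\iota_j(W_{\lambda_j(t)},0)-\boldsymbol u^*\Big\|_{\cE}+\frac{\lambda_1(t)}{T-t}+\sum_{j=2}^N\frac{\lambda_j(t)}{\lambda_{j-1}(t)}\to0 .
\end{equation}
We number the bubbles from the outside in, which reverses the convention of \cite{GZ,JL}. From these two papers we use only \eqref{res}.

\subsection{Statement of the main result}
The decomposition \eqref{res} does not say which signs, scales and radiation terms can appear. We show that half a derivative above the energy space, all three are forced. Put
\begin{equation}\label{omega}
q=\|\Lambda W\|_{L^2}^2,\qquad \omega^2=-\frac1q\int f'(W)\Lambda W\,dx=\frac{2p^2\gamma^p|\mathbb S^{D-1}|}{q},
\end{equation}
and define
\begin{gather*}
a_j=\frac{D-2}{2(D-4)}\Big(\frac{D-2}{D-6}\Big)^{j-1}-\frac12\qquad(j\ge1),\\
c_1=\Big((D-4)\,\omega^2(\gamma/4)^p\Big)^{-\frac1{D-4}},\qquad c_j=\Big(\frac{a_jc_{j-1}^p}{\omega^2}\Big)^{\frac1{p-2}}\qquad(j\ge2).
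\end{gather*}
In particular $a_1=1/(D-4)$.

\begin{thm}[Signs and scales]\label{main}
Let $D\ge7$ and $\alpha\ge0$. Let $u$ be a radial type II blow-up solution of \eqref{NLW} with data in $H^{3/2}\times H^{1/2}$, decomposed as in \eqref{res}. Then $\iota_1=\dots=\iota_N$, and for $1\le j\le N$,
\[
\lambda_j(t)=(c_j+o(1))\,\frac{T-t}{|\log(T-t)|^{a_j}}\qquad\text{as }t\to T .
\]
\end{thm}

\begin{thm}[Radiation]\label{rad}
Under the same assumptions, let $m(R)=(\gamma c_1/2)^p|\log R|^{-\frac{p}{D-4}}$. Then, as $R\to0$,
\[
\Big\|\boldsymbol u^*-2\iota_1m(R)\Big(\frac{\cos(p\pi/2)}{r^{p}},\,-\frac{p\sin(p\pi/2)}{r^{p+1}}\Big)\Big\|_{\cE(R,2R)}=o(m(R)).
\]
\end{thm}

\begin{Rmk}
Apart from $T$, $N$ and one sign, the leading behaviour depends neither on the data nor on $\alpha$. For such data, bubbles of opposite signs and rates $(T-t)^{1+\nu}$ with $\nu>0$ are impossible. Moreover $\boldsymbol u^*\notin H^{1+\eps}_{\rm loc}\times H^{\eps}_{\rm loc}$ for every small $\eps>0$, since that regularity would give $\|\boldsymbol u^*\|_{\cE(R,2R)}\lesssim R^\eps$. These are rigidity statements: we do not construct blow-up solutions, and we make no claim about rougher data.
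\end{Rmk}

Radial soliton resolution for the undamped equation goes back to Duyckaerts, Kenig and Merle \cite{DKM13,DKM23}. The question of which configurations occur is raised explicitly in \cite{JL}. In low dimensions, one-bubble blow-up was constructed by Krieger, Schlag and Tataru \cite{KST}, Hillairet and Rapha\"el \cite{HR} and Jendrej \cite{J17}, and a continuum of rates appears. Known rigidity results include bounds on the speed of one bubble in terms of the radiation \cite{J16}, the exclusion of pure two-bubbles with opposite signs \cite{J18}, and Shen's exclusion of radial multi-bubbles for $D=3$ \cite{Sh}. See also \cite{JZZ} for global pure multi-bubbles in dimension five.

The closest results concern other equations. For $k$-equivariant wave maps, which correspond to $D=2k+2$, Rapha\"el and Rodnianski \cite{RR} constructed an open set of one-bubble solutions with the exponent $a_1$ when $k\ge2$. The analogous law for the Yang--Mills equation was predicted in \cite{BOS}. Bubble towers for wave maps were constructed in \cite{JK,KP,HK}, and Jendrej, Yin and Zhao \cite{JYZ} excluded blow-up with smooth radiation. Kim and Merle \cite{KM} classified the bounded radial solutions of the critical heat equation for $D\ge7$. Those solutions are global and their signs alternate, but their exponents obey the same recursion as the $a_j$. We know of no earlier classification of the blow-up rates for \eqref{NLW} with $D\geq7$, even for one bubble.

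\subsection{The outline of the proof}
Let $\tau=T-t$, $s=-\log\tau$ and $y_j=\lambda_j/\tau$. A dot denotes $d/ds$. The proof has three steps.

\medskip\noindent
\textbf{Step 1: reflection in the light cone.}
The ground state can be deformed into an exact self-similar solution. This solution is singular on the cone $r=\tau$, and the singularity disappears when its mirror image is added. Near the origin, the image of the first bubble looks like an additional bubble with the same sign and with $y_0=4/(\gamma y_1)$. Setting $\iota_0=\iota_1$, we shall justify the system
\begin{equation}\label{formal}
\frac{\dot y_j}{y_j}\approx-\iota_j\iota_{j-1}\,\omega^2\,\frac{y_j^{p-2}}{y_{j-1}^{p}},\qquad 1\le j\le N .
\end{equation}
Exact self-similar profiles of this kind are classical and were used for the Yang--Mills equation in \cite{BOS}. They replace a long asymptotic expansion, which the low regularity of $f$ would obstruct.

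\medskip\noindent
\textbf{Step 2: a smoothing estimate.}
To justify \eqref{formal} at all scales at once, we control the remainder $g$ in the norm $\|g/r^2\|_{L^2_{t,x}}$. In the parabolic problem \cite{KM}, a bound of this strength comes from dissipation. For wave maps, Hwang and Kim \cite{HK} obtain an $\dot H^2$ bound in a bootstrap regime from a Morawetz functional based on the Bogomol'nyi factorization. Here the linearized operator has a negative eigenvalue, and we know only that $\lambda_j'\to0$. We prove a Kato smoothing estimate under this sole assumption on the motion of the scales, in the spirit of local energy decay on slowly varying backgrounds \cite{MST}.

\medskip\noindent
\textbf{Step 3: from resolution to the universal law.}
The smoothing estimate and a Riccati inequality show that every solution enters the regime where $\log y_j$ varies slowly. In that regime the errors in \eqref{formal} are integrable, after a correction of the scales in the manner of \cite{JL,KM}. Solving \eqref{formal} from the outside in gives Theorem~\ref{main}, and Theorem~\ref{rad} follows by propagating the profile up to time $T$.

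\begin{Rmk}
The assumption $D\ge7$ gives $r\Lambda W\in L^2$ and a positive exponent $p-2$ in \eqref{formal}. Both fail for $D=6$.
\end{Rmk}

Section~2 collects linear estimates and the properties of the profiles. Section~3 proves the smoothing estimate. Section~4 contains the modulation analysis, and Section~5 proves the two theorems.

\section{Preliminaries}
We write $\la\cdot,\cdot\ra$ for the scalar product of $L^2(\R^D)$, $V=f'(W)$ and $L=-\Delta-V$. Then $L\Lambda W=0$, $|\Lambda^kW|\lesssim_k W$ and $\la\Lambda^2W,\Lambda W\ra=-q$. We fix a radial $Z\in C_0^\infty(\R^D\setminus\{0\})$ with $\la Z,\Lambda W\ra=1$. We also fix a smooth radial cut-off $\chi$ that equals $1$ for $r\le\frac14$ and $0$ for $r\ge\frac12$.

\subsection{Linear estimates}
Let $\Box=\partial_t^2-\Delta$ and let $\Box^{-1}$ be its retarded inverse. Let $H$ be the radial subspace of $L^2(\R^{1+D})$, let $K=r^{-1}\Box^{-1}r^{-1}$, and let $1_k$ be the indicator function of $\{2^k\le r<2^{k+1}\}$. The Morawetz estimate in dimension $D\ge4$ \cite{MS,MT} reads
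\[
\|r^{-3/2}\Box^{-1}F\|_{H}\lesssim\sum_l2^{l/2}\|1_lF\|_H .
\]
Together with its dual, it gives
\begin{equation}\label{block}
\|1_kK1_l\|_{H\to H}\lesssim2^{-|k-l|/2}.
\end{equation}
Hence $K$ is bounded on $H$, which is the estimate of Kato and Yajima \cite{KY}. Its homogeneous form is
\begin{equation}\label{kato}
\|r^{-1}e^{\pm it|\nabla|}\phi\|_{L^2_{t,x}}\lesssim\|\phi\|_{\dot H^{1/2}} .
\end{equation}
The Fourier transform in $t$ turns $\Box^{-1}$ into the free resolvent $R_0(\xi)=(-\Delta-(\xi-i0)^2)^{-1}$. By the limiting absorption principle \cite{Ag,Je}, the operator $\la r\ra^{-5/4}R_0(\xi)\la r\ra^{-5/4}$ is compact on $L^2$, is norm continuous in $\xi\in\R$, and tends to zero as $|\xi|\to\infty$.

\begin{lemma}\label{lem:free}
\textup{(i)} $\|r^{-1}\partial_t\Box^{-1}F\|_H\lesssim\|r\nabla F\|_{L^2_{t,x}}$.

\textup{(ii)} For every $\eps>0$ there are $C_\eps$ and an operator $K^\eps$ with $\|K-K^\eps\|\le\eps$ and the following properties. Its kernel is supported where $C_\eps^{-1}\le r/r'\le C_\eps$ and $|t-t'|\le C_\eps r$. For Lipschitz functions $\zeta(t)$,
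\[
\|[\zeta,K^\eps]F\|_H\le C_\eps\|\zeta'\|_{L^\infty}\|rF\|_H .
\]
\end{lemma}
\begin{proof}
For (i), write $|\xi|R_0(\xi)=R_0(\xi)|\nabla|-(|\nabla|+|\xi|)^{-1}$. The first term is handled by the boundedness of $K$ and of the Riesz transforms on $L^2(r^2dx)$. For the second, Hardy's inequality gives $\|r^{-1}(|\nabla|+|\xi|)^{-1}F\|_{L^2}\lesssim\|F\|_{L^2}\lesssim\|r\nabla F\|_{L^2}$.

For (ii), use \eqref{block} to discard the blocks with $|k-l|>k_0$. The symbol of $1_kK1_0$ is norm continuous and vanishes at infinity. It is therefore a uniform limit of Fourier transforms of continuous, compactly supported, operator-valued kernels. Make this approximation for $|k|\le k_0$, rescale it to all $l$, and sum the almost orthogonal blocks. The commutator bound holds for each block, and hence for the sum.
\end{proof}

\begin{lemma}[Persistence of regularity]\label{lem:reg}
Let $u$ solve \eqref{NLW} with data in $H^{3/2}\times H^{1/2}$. On compact subintervals of $[0,T)$, $(u,u_t,u_{tt})$ is bounded in $H^{3/2}\times H^{1/2}\times H^{-1/2}$, and $r^{-1}\nabla_{t,x}u\in L^2_{t,x}$.
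\end{lemma}
\begin{proof}
Let $q_0=2(D+1)/(D-1)$. The difference $w=u(t,x+x_0)-u(t,x)$ solves $\Box w=Pw-\alpha w_t$, where the $L^{(D+1)/2}_{t,x}$ norm of $P$ is small on short intervals, uniformly in $x_0$. The classical Strichartz estimate gives
\[
\|w\|_{L^{q_0}_{t,x}}+\sup_t\|(w,w_t)\|_{\dot H^{1/2}\times\dot H^{-1/2}}\lesssim|x_0| .
\]
So $(u,u_t)$ is bounded in $H^{3/2}\times H^{1/2}$, $\nabla u\in L^{q_0}_{t,x}$ and $\nabla f(u)\in L^{q_0'}_{t,x}$. By Sobolev's inequality $f(u)$ is bounded in $H^{-1/2}$, and then so is $u_{tt}$. The last assertion follows from Duhamel's formula, \eqref{kato}, the dual Strichartz estimate and the Christ--Kiselev lemma \cite{CK}, which applies because $q_0'<2$.
\end{proof}

\subsection{Self-similar profiles}
Let $\rho=(\tau^2-r^2)^{1/2}$, which is imaginary for $r>\tau$. For small $y>0$ define, with principal powers,
\[
U_y^\pm=\Big(\frac y2(\tau\pm\rho)+\frac2{\gamma y}(\tau\mp\rho)\Big)^{-p},\qquad U_y=U_y^++U_y^- .
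\]
The bracket has the form $\phi=A\tau\mp B\rho$ with $A^2-B^2=4/\gamma$. Since $\Box\rho=D/\rho$, a direct computation gives
\[
\Box(\phi^{-p})=p(p+1)(A^2-B^2)\phi^{-p-2}=\phi^{-p-2}.
\]
Thus $\Box U_y^\pm=f(U_y^\pm)$ for $r<\tau$. In that region $U_y^+=W_{y(\tau+\rho)/2}$, while $U_y^-(t,0)=(4\tau/(\gamma y))^{-p}$. The sum $U_y$ is even in $\rho$, so it is real and smooth across the cone. Its tail is a multiple of
\[
\cV=r^{-2p}\big((\tau+\rho)^p+(\tau-\rho)^p\big),
\]
which is a smooth free wave for $r>0$, $\tau\ge0$. For $r\ge\tau$ we have $\cV=2r^{-p}\cos(p\arccos(\tau/r))$, and hence
\begin{equation}\label{VT}
(\cV,\partial_t\cV)|_{t=T}=2\big(r^{-p}\cos(p\pi/2),\,-p\,r^{-p-1}\sin(p\pi/2)\big).
\end{equation}

Throughout, $\partial_0$ is the derivative in $t$ with all modulation parameters frozen, and $\Box U_y$ is computed with $y$ frozen. Let $\cD$ be any product of at most four of the operators $y\partial_y$, $r\partial_r$, $\tau\partial_0$. All the profiles are homogeneous in $(\tau,x)$, so we state estimates at $\tau=1$. The explicit formulas give
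\begin{align}
&U_y^+\simeq W_y,\quad U_y^-\simeq y^p,\quad |\cD U_y^\pm|\lesssim U_y^\pm,\quad |\cD(U_y^+-W_{y\tau})|\lesssim r^2W_y&&(r\le\tfrac12),\label{U1}\\
&|\cD(U_y-(\gamma y/2)^p\cV)|+|\cD\Box U_y|\lesssim y^{p+2}&&(\tfrac14\le r\le200),\label{U2}\\
&|\cD(U_y-W_{y\tau})|\lesssim(y^2+r^2)W_y&&(r\le200).\label{U3}
\end{align}
Here $\tau\partial_0W_{y\tau}=-y\partial_yW_{y\tau}=\Lambda W_{y\tau}$.

\subsection{Static multi-bubble estimates}
Given signs $\iota_1,\dots,\iota_N$ and $y_1\gg\dots\gg y_N$, we set $\iota_0=\iota_1$, $y_0=4/(\gamma y_1)$, $y_{N+1}=0$ and $\lambda_j=\tau y_j$. For $1\le j\le N$ let
\[
\sigma_j=\iota_j\iota_{j-1},\qquad \mu_j=\frac{y_j}{y_{j-1}},\qquad z_j=\omega^2\frac{y_j^{p-2}}{y_{j-1}^p},\qquad z=\max_jz_j .
\]
Terms with index $N+1$ are zero. We write $W_j=W_{\lambda_j}$, $V_j=f'(W_j)$, $Q_j=\Lambda W_j$, $U_j=U_{y_j}$ and
\[
\cU=\sum_{j=1}^N\iota_jU_j,\qquad \cI=f(\cU)-\sum_{j=1}^N\iota_j\Box U_j .
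\]
For distinct $i,l\in\{0,\dots,N\}$ let $J_{il}=\min(V_iW_l,V_lW_i)$. Put $J_j=\sum_{i\ne j}J_{ij}$ and $J=\sum_{i<l}J_{il}$. In the next lemma $\tau=1$, norms are taken in $L^2(r\le100)$, and $o(1)$ refers to the limit $\max_j\mu_j\to0$. Note that $\mu_1\simeq y_1^2$.

\begin{lemma}[Interactions]\label{lem:int}
\textup{(i)} We have
\[
\|J\|^2\lesssim\sum_j\mu_j^2z_j,\qquad \|rJ\|=o(1),\qquad y_j^{-4}\|r^2J_j\|^2\lesssim\mu_j^{1/4}z_j+\mu_{j+1}^2z_{j+1}.
\]
For distinct $i,j\ge1$, the integral $\int W_iW_j$ is $o(y_iy_j)$, $o(y_j^2)$ and $O(y_j^2z)$.

\textup{(ii)} Let $r^p|g|=o(1)$ uniformly, and let $\partial\in\{\partial_0,y\partial_y\}$. For $r\le100$,
\[
|\cI|\lesssim J,\qquad r^2\Big|f'(\cU+g)-\sum_jV_j\Big|=o(1),\qquad |f'(\cU+g)\,\partial U_j-\partial\Box U_j|\lesssim V_j|g|+J .
\]
For $r\le\frac12$ we also have $|f'(\cU+g)-f'(U_j^+)|\,W_j\lesssim V_j|g|+J_j$.

\textup{(iii)} If $|\psi-\chi Q_j|\lesssim r^2\chi W_j$, then
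\[
y_j^{-2}\la\cI,\psi\ra=-(\iota_{j-1}+o(1))\,q\,z_j+O(\mu_{j+1}^2z_{j+1}).
\]
\end{lemma}
\begin{proof}
(i) Let $i<l$ and $\theta=\lambda_l/\lambda_i$, and rescale to $\lambda_i=1$. On the intervals separated by the radii $\theta$, $\sqrt\theta$ and $1$, the function $J_{il}$ is bounded by constant multiples of $\theta^{-2}$, $\theta^2r^{-4}$, $\theta^pr^{-2p}$ and $\theta^pr^{-2p-4}$. Undoing the scaling,
\[
\|r^kJ_{il}\|_{L^2(\R^D)}^2\lesssim\lambda_i^{2k-2}\,|\log\theta|\,\theta^{\min(2k+2p-2,\,k+p+1,\,2p)},\qquad k=0,1,2 .
\]
The exponent exceeds $p$ for $k=0,1$ and is at least $p+\frac52$ for $k=2$. Similarly $\int W_iW_l\lesssim\lambda_i^2\theta^p$. All the assertions follow from $\omega^2\mu_j^p=y_j^2z_j=y_{j-1}^2\mu_j^2z_j$.

(ii) For $r\le\frac12$, the function $\cU$ is a signed sum of the $2N$ exact solutions $U_j^\pm$, with $U_j^+\simeq W_j$ and $U_j^-\lesssim W_0\lesssim W_1$. Since $0<2/p<1$,
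\[
|f'(A+B)-f'(A)|\lesssim\min\big(|A|^{\frac2p-1}|B|,\ |B|^{\frac2p}\big),
\]
and the right side is subadditive in $|B|$. Apply this with $A=\iota_jU_j^\pm$ and use \eqref{U1}. For the first two estimates, take for $A$ the largest summand at the given point. For $r\ge\frac12$ use \eqref{U2}, $J\gtrsim y_1^{p+2}$ and $|g|^{2/p}W_j\lesssim V_j|g|+f(W_j)$.

(iii) Let $I_i=[\sqrt{\lambda_i\lambda_{i+1}},\sqrt{\lambda_i\lambda_{i-1}}]$ for $i\ge2$, and $I_1=[\sqrt{\lambda_1\lambda_2},\frac12]$. On $I_i$ the bubble $W_i$ dominates up to a constant, so
\[
|\cI|\lesssim V_i(W_{i+1}+\lambda_{i-1}^{-p})\lesssim f(W_i).
\]
The regions with $i>j$ therefore contribute $O(\mu_{j+1}^p)$ to $\la\cI,\psi\ra$. Since $W_j\lesssim\lambda_j^pr^{-2p}$, a region with $i<j$ contributes $O((\lambda_j/\lambda_i)^p(\mu_{i+1}+\mu_i^p))=o(\mu_j^p)$. On $I_j$ we have $\int V_jW_jW_{j+1}\lesssim\mu_{j+1}^p$. The integral of $\lambda_{j-1}^{-p}V_jW_j$ outside $\{\ell^{-1}\le r/\lambda_j\le\ell\}$ is an arbitrarily small multiple of $\mu_j^p$ for large $\ell$. On that set, Taylor's formula gives
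\[
\cI=(\iota_{j-1}+o(1))\lambda_{j-1}^{-p}V_j+O(V_jW_{j+1}).
\]
For $j=1$ the main term comes from $U_1^-$. Finally $\int V_jQ_j=-q\omega^2\lambda_j^p$ by \eqref{omega}.
\end{proof}

\begin{lemma}[Weighted coercivity]\label{lem:coer}
For every $\delta>0$ there are finitely many radial functions $\varphi_l\in C_0^\infty(\R^D\setminus\{0\})$ such that all radial $g$ with $\la g,Z\ra=0$ satisfy
\[
\int\frac{Vg^2}{r^2}\le\delta\int\Big(\frac{|\nabla g|^2}{r^2}+\frac{g^2}{r^4}\Big)+\sum_l\la g,L\varphi_l\ra^2 .
\]
\end{lemma}
\begin{proof}
Let $(\psi_l)$ be a dense sequence of radial test functions, and try $\varphi_l=n\psi_l$ for $l\le n$. If this fails for every $n$, we obtain functions $g_n$ with $\int Vg_n^2/r^2=1$ that are bounded in the norm on the right. Since $r^2V$ vanishes at $0$ and at $\infty$, a weak limit $g$ is nonzero. It satisfies $Lg=0$ for $r>0$ and $\la g,Z\ra=0$. The radial solutions other than multiples of $\Lambda W$ behave like $r^{-2p}$ at the origin and have infinite norm. So $g=0$, a contradiction.
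\end{proof}

\section{A smoothing estimate near multi-bubbles}
The following estimate is uniform in the scales and in the length of the time interval. Its last term accounts for the negative eigenvalue of $L$.

\begin{prop}\label{prop:lin}
There are $\eta,R,C>0$, depending only on $D$ and $N$, with the following property. Let $\lambda_1,\dots,\lambda_N$ be positive $\eta$-Lipschitz functions on $[t_0,t_1]$ with $\lambda_{j+1}\le\eta\lambda_j$. Let $k$ be radial and zero for $t<t_0$, with $k/r\in L^2((t_0,t_1)\times\R^D)$. Suppose that
\[
k=\Box^{-1}\Big(\sum_jV_jk\Big)+\phi\qquad\text{for }t<t_1 .
\]
Then
\[
\begin{aligned}
\int_{t_0}^{t_1}\|k/r\|_{L^2}^2\,dt\le{}& C\int_{t_0}^{t_1}\Big(\|\phi/r\|_{L^2}^2+\sum_j\lambda_j^{-4}\la k,Q_j\ra^2\Big)dt\\
&+C\sum_j\int_{t_1-R\lambda_j(t_1)}^{t_1}\lambda_j^{-2}\|k\|^2_{L^2(r\le R\lambda_j)}\,dt .
\end{aligned}
\]
\end{prop}
\begin{proof}
Extend the scales by constants, and set $k=0$ for $t>t_1$. Let
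\[
A=r\la r\ra^{-5/4},\qquad B=r^2V/A,\qquad \psi=\la r\ra^{5/4}\Lambda W .
\]
The functions $A$ and $B$ tend to zero at $0$ and at $\infty$, and $\psi\in L^2$ because $p>\frac94$. Put $A_j=A(r/\lambda_j)$, $B_j=B(r/\lambda_j)$, $\psi_j=\lambda_j^{-D/2}\psi(r/\lambda_j)$ and $n_j=A_jk/r$. Then $\la n_j,\psi_j\ra=\lambda_j^{-2}\la k,Q_j\ra$ and
\begin{equation}\label{BS}
k/r=K\sum_iB_in_i+\phi/r\qquad\text{for }t<t_1 .
\end{equation}
With $\cA=A_jKB_j$, we first prove that
\begin{equation}\label{one}
\|n\|_H\lesssim\|(1-\cA)n\|_H+\|\la n,\psi_j\ra\|_{L^2_t},\qquad n\in H .
\end{equation}

\medskip\noindent
\textbf{Step 1. A constant scale.}
We may take $\lambda_j=1$. The symbol of $\cA$ is $\cA(\xi)=\la r\ra^{-5/4}R_0(\xi)V\la r\ra^{5/4}$. By Plancherel's theorem it suffices to prove \eqref{one} for each $\xi$, with a uniform constant. Suppose that this fails. Since $\cA(\xi)$ is compact, continuous and small for large $|\xi|$, there are $\xi\in\R$ and a radial $n\ne0$ with $n=\cA(\xi)n$ and $\la n,\psi\ra=0$. Then $w=\la r\ra^{5/4}n$ satisfies $w=R_0(\xi)Vw$. For $\xi\ne0$ this forces $w=0$, because a short-range Schr\"odinger operator has neither positive eigenvalues nor positive resonances \cite{Ag}. For $\xi=0$, $w$ is a radial solution of $Lw=0$ that is regular at the origin, hence a multiple of $\Lambda W$. It is orthogonal to $\Lambda W$, so again $w=0$.

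\medskip\noindent
\textbf{Step 2. A slowly varying scale.}
Fix a small $\eps$. Approximate $A$ and $B$ uniformly within $\eps$ by continuous functions with compact support in $(0,\infty)$, and replace $K$ by $K^\eps$. The resulting operator $\cA^\eps$ satisfies $\|\cA-\cA^\eps\|\lesssim\eps$, and it only connects times with $|t-t'|\le C_\eps\lambda_j(t)$.

Take $\zeta\in C_0^\infty(-1,1)$ with $\sum_{l\in\mathbb Z}\zeta(\cdot-l)^2=1$. For a large $P$, put
\[
\vartheta(t)=P^{-1}\int_{t_0}^t\lambda_j^{-1},\qquad \zeta_l=\zeta(\vartheta-l),\qquad I_l=\{|\vartheta-l|\le2\}.
\]
On $I_l$ the scale varies by a factor $1+O(P\eta)$. Let $\cA_l^\eps$ and $\psi^l$ be formed with the scale frozen at a point of $I_l$. Step 1 gives
\[
\|\zeta_ln\|_H\lesssim\|(1-\cA_l^\eps)\zeta_ln\|_H+\|\la\zeta_ln,\psi^l\ra\|_{L^2_t}+\eps\|\zeta_ln\|_H .
\]
Choose $P$ large in terms of $\eps$, and then $\eta$ small. The functions $(\cA^\eps-\cA_l^\eps)\zeta_ln$ and $[\zeta_l,\cA^\eps]n$ then involve only times in $I_l$. Both have norm $O(\eps\|1_{I_l}n\|_H)$, the second by Lemma~\ref{lem:free}(ii). Also $\|\psi^l-\psi_j\|_{L^2}\le\eps$ on $I_l$. Therefore
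\[
\|\zeta_ln\|_H\lesssim\|\zeta_l(1-\cA^\eps)n\|_H+\|\zeta_l\la n,\psi_j\ra\|_{L^2_t}+\eps\|1_{I_l}n\|_H .
\]
Squaring and summing over $l$ proves \eqref{one}.

\medskip\noindent
\textbf{Step 3. Several scales.}
For $i\ne j$, the same approximation of $A_jKB_i$ is zero when $\eta$ is small. Otherwise there would be times with $|t-t'|\le C_\eps\lambda_j(t)$ at which $\lambda_j(t)$ and $\lambda_i(t')$ are comparable, with constants depending only on $\eps$. This contradicts the assumptions on the scales. Hence $\|A_jKB_i\|\lesssim\eps$.

We apply \eqref{one} to $n_j$. For $t<t_1$, \eqref{BS} gives $(1-\cA)n_j=\sum_{i\ne j}A_jKB_in_i+A_j\phi/r$. For $t>t_1$ we have $(1-\cA)n_j=-\cA n_j$. Up to an error $O(\eps\|n_j\|_H)$ this equals $-\cA^\eps n_j$, which depends only on the values of $k$ for $t\ge t_1-R\lambda_j(t_1)$ and $r\le R\lambda_j$, with $R=R(\eps)$. Summing over $j$ and absorbing the terms of size $\eps$, we bound $\sum_j\|n_j\|_H^2$ by the right side of the proposition. Now use \eqref{BS} once more.
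\end{proof}

\section{Modulation and control of the remainder}
From now on $u$ is as in Theorem~\ref{main}, $o(1)$ refers to the limit $s\to\infty$, and $\|\cdot\|$ is the $L^2$ norm on the ball $\{r\le100\tau\}$. Estimates at a fixed time are scale invariant, and we usually prove them at $\tau=1$. The damping coefficient then becomes $\alpha e^{-s}$.

\subsection{Basic modulation}
The energy of $\boldsymbol u^*$ in $\{r\le200\tau\}$ tends to zero. By \eqref{res}, \eqref{U3} and the implicit function theorem, we may change each scale by a factor $1+o(1)$ so that $y_j\in C^1$ and
\[
u=\cU+g,\qquad \la g,Z_{\lambda_j}\ra=0,\qquad \|(g,u_t)\|_{\cE(0,200\tau)}=o(1).
\]
The radial Sobolev inequality gives $r^p|g|=o(1)$ for $r\le100\tau$, so Lemma~\ref{lem:int} applies. Put $\Gamma_j=y\partial_yU_y|_{y=y_j}$. We define velocity parameters $b_j\in C^1$ and a second remainder $h$ by
\[
u_t=\sum_j\iota_j\Xi_j+h,\qquad \Xi_j=\partial_0U_j+\frac{b_j}\tau\Gamma_j,\qquad \la h,\chi(r/\tau)Q_j\ra=0 .
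\]
This is possible because at $\tau=1$, by \eqref{U3} and Lemma~\ref{lem:int}(i),
\begin{equation}\label{gram}
\la\Gamma_i,\chi Q_j\ra=-(q\delta_{ij}+o(1))y_iy_j .
\end{equation}
In particular $y_j|b_j|+\|h\|=o(1)$. Write $|b|=\max_j|b_j|$ and
\[
X=\tau^2\big(\|h/r\|^2+\|g/r^2\|^2\big),\qquad S=\sum_j\mu_j^2z_j+e^{-2s}.
\]
By Lemma~\ref{lem:reg} and Hardy's inequality, $X$ is locally integrable. The derivative $\partial_0$ freezes $y_j$, $b_j/\tau$ and their time derivatives. With $F_j=\partial_t\Xi_j-\partial_0\Xi_j$, the equation becomes
\begin{align}
g_t&=h+\frac1\tau\sum_j\iota_j\Big(b_j-\frac{\dot y_j}{y_j}\Big)\Gamma_j,\label{gt}\\
h_t&=\Delta g+f(u)-f(\cU)+\cI-\alpha u_t-\sum_j\iota_j\Big(F_j+\frac{b_j}\tau\partial_0\Gamma_j\Big).\label{ht}
\end{align}
At $\tau=1$ we have $F_j=(\dot y_j/y_j)\,y\partial_y\Xi_j+(\dot b_j+b_j)\Gamma_j$.

\begin{lemma}[Modulation estimates]\label{lem:mod}
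We have $\lambda_j'=o(1)$ and
\begin{gather}
|\dot y_j/y_j-b_j|\lesssim\tau\|h/r\|+o(1)\,\tau\|g/r^2\|\lesssim\sqrt X,\label{m1}\\
y_j|\dot b_j|\lesssim\sqrt S+o(1)(|b|+\sqrt X),\label{m2}\\
\dot b_j=b_j-b_j^2+\sigma_jz_j+e_j,\label{m3}
\end{gather}
where $|e_j|\lesssim o(1)(|b|+|b|^2+z)+X+(1+|b|)\sqrt X+e^{-s}$.
\end{lemma}
\begin{proof}
Take $\tau=1$. Differentiating $\la g,Z_{\lambda_j}\ra=0$ gives
\[
|\la g_t,\lambda_j^{-2}Z_{\lambda_j}\ra|\lesssim|\lambda_j'|\min\big(y_j^{-1}\|g/r\|,\ \|g/r^2\|\big).
\]
Insert $g_t=u_t-\partial_0\cU-\sum_i\iota_i(\dot y_i/y_i)\Gamma_i$ and multiply by $y_j$. As in \eqref{gram}, the system for the $\dot y_i$ is almost diagonal. So $\dot y_j=o(1)$, and $\lambda_j'=\dot y_j-y_j=o(1)$. Now insert \eqref{gt} instead. Since $\la\Gamma_i,\lambda_j^{-2}Z_{\lambda_j}\ra=-\delta_{ij}+o(1)$, we obtain \eqref{m1}.

Differentiating $\la h,\chi Q_j\ra=0$ gives
\begin{equation}\label{hQ}
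|\la h_t,\chi Q_j\ra|\lesssim y_j|\lambda_j'|\,\|h/r\|+y_j^p\|h/r\| .
\end{equation}
Also $|\la\Delta g+V_jg,\chi Q_j\ra|=|\la g,[\Delta,\chi]Q_j\ra|\lesssim y_j^p\sqrt X$. By Lemma~\ref{lem:int},
\begin{equation}\label{NL}
\Big\|f(u)-f(\cU)-\sum_iV_ig\Big\|+\|\cI\|\lesssim\sqrt S+o(1)\|g/r^2\|,
\end{equation}
and $\|r^2V_iQ_j\|=o(y_j)$ for $i\ne j$. Pair \eqref{ht} with $\chi Q_j/y_j$ and use \eqref{gram}. The terms of $F_i+b_i\partial_0\Gamma_i$ that do not contain $\dot b_i$ have norm $\lesssim y_i(|b_i|+(1+|b_i|)|\dot y_i/y_i|)=o(1)(|b|+\sqrt X)$. This proves \eqref{m2}.

For \eqref{m3} we pair \eqref{ht} with $\chi Q_j/y_j^2$. By Lemma~\ref{lem:int}(i)--(ii) and $V_j\lesssim y_j^2r^{-4}$,
\begin{equation}\label{quad}
y_j^{-2}\int_{r\le1/2}|f(u)-f(\cU)-f'(U_j^+)g|\,W_j\lesssim X+\mu_j^{1/4}z_j+\mu_{j+1}^2z_{j+1}.
\end{equation}
Replacing $f'(U_j^+)$ by $V_j$ costs $O(y_j\sqrt X)$, by \eqref{U1}. The term $\cI$ is given by Lemma~\ref{lem:int}(iii). The damping contributes $O(e^{-s}(1+|b|))$. By \eqref{U3}, up to relative errors $O(y_j^2+r^2)$ measured against $W_j$, we may replace $\Gamma_j$, $\partial_0\Gamma_j$ and $y\partial_y\Xi_j$ by $-Q_j$, $-\Lambda Q_j$ and $(b_j-1)\Lambda Q_j$. Since $\la\Lambda Q_j,Q_j\ra=-qy_j^2$,
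\[
y_j^{-2}\la F_j+b_j\partial_0\Gamma_j,\chi Q_j\ra=q\Big((1-b_j)\frac{\dot y_j}{y_j}-\dot b_j\Big)+o(1)\Big(|\dot b_j|+|b_j|+(1+|b_j|)\frac{|\dot y_j|}{y_j}\Big).
\]
By Lemma~\ref{lem:int}(i), the terms with index $i\ne j$ are errors of the same form, with index $i$. We use \eqref{m1} and \eqref{hQ}, and solve the almost diagonal system for the $\dot b_j$.
\end{proof}

\subsection{The space-time estimate}
For $s_0\le s_*\le s_1-2$, define on $[s_0,s_1]$ the weights
\[
\Theta(s)=e^{-|s-s_*|/2}\min(1,s_1-s)^2,\qquad \Theta_1(s)=e^{-|s-s_*|/2}1_{[s_1-2,s_1]}(s),
\]
and extend them by zero for $s>s_1$. Then $|\dot\Theta|\lesssim\Theta+\sqrt{\Theta\Theta_1}$. The function $\varpi=e^{-s}\Theta$ is nonincreasing, and
\begin{equation}\label{weight}
\varpi(s)-\varpi(s+\delta)\lesssim\delta e^{-s}\big(\Theta+\sqrt{\Theta\Theta_1}\big)(s),\qquad 0\le\delta\le1 .
\end{equation}
Note that $\varpi\tau^{-2}dt=\Theta\,ds$. Let $X'=\tau^2\|\nabla g/r\|_{L^2(r\le25\tau)}^2$.

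\begin{prop}\label{prop:st}
There is $C>0$ such that for every $\eps>0$ one can find an arbitrarily large $s_0$, and a constant $C_0$ depending on $u$ and $s_0$, with
\[
\int\Theta\,(X+X')\,ds\le\int\Theta\,(CS+\eps|b|^2)\,ds+C_0e^{-s_*/2}+Ce^{-(s_1-s_*)/2}
\]
whenever $s_0\le s_*\le s_1-2$.
\end{prop}
\begin{proof}
Choose $s_0$ large with $X(s_0)<\infty$, and let $t_0$ be the corresponding time. In this proof $\eps$ denotes any quantity that tends to zero as $s_0\to\infty$.

\medskip\noindent
\textbf{Step 1. The velocity remainder.}
Let $\partial_\alpha=\partial_t+\alpha/2$. Differentiating \eqref{NLW} gives $(\partial_\alpha^2-\Delta)u_t=f'(u)u_t+\alpha^2u_t/4$. With $\widetilde F_j=F_j+\alpha\Xi_j/2$ we have $\partial_\alpha\Xi_j=\partial_0\Xi_j+\widetilde F_j$, and then
\[
\partial_\alpha^2\Xi_j=\partial_0^2\Xi_j+\partial_0\widetilde F_j+\partial_\alpha\widetilde F_j .
\]
Consequently
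\begin{equation}\label{heq}
(\partial_\alpha^2-\Delta)h=\sum_jV_jh+F_0-\partial_\alpha\sum_j\iota_j\widetilde F_j,
\end{equation}
where
\[
F_0=\Big(f'(u)-\sum_jV_j\Big)h+\frac{\alpha^2}4u_t+\sum_j\iota_j\Big(f'(u)\Xi_j-(\partial_0^2-\Delta)\Xi_j-\partial_0\widetilde F_j\Big).
\]
Take $\tau=1$. For $r\le200$,
\[
|\widetilde F_j|+|r\nabla\widetilde F_j|+|\partial_0\widetilde F_j|\lesssim\Big(|\dot b_j|+|b_j|+(1+|b_j|)\Big(\frac{|\dot y_j|}{y_j}+e^{-s}\Big)\Big)W_j .
\]
By Lemma~\ref{lem:int}(ii), $|f'(u)\Xi_j-(\partial_0^2-\Delta)\Xi_j|\lesssim(1+|b_j|)(V_j|g|+J)$. Moreover $\|rV_jg\|\lesssim y_j\sqrt X$, $y_j(1+|b_j|)=o(1)$, and $\|rJ\|$ is both $O(\sqrt S)$ and $o(1)$. Let $\widetilde\chi$ be a smooth function of $r/\tau$ that equals $1$ for $r\le100\tau$ and $0$ for $r\ge200\tau$. With Lemma~\ref{lem:mod} we obtain, for general $\tau$,
\begin{equation}\label{src}
\|rF_0\|^2+\sum_j\|r\nabla(\widetilde\chi\widetilde F_j)\|_{L^2}^2\lesssim\tau^{-2}(S+\eps|b|^2+\eps X).
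\end{equation}

Let $1_\Omega$ be the indicator function of $\{r\le100\tau\}$, and define on all of space
\[
k=k^0+\Box^{-1}\Big(e^{\alpha t/2}1_\Omega\Big(\sum_jV_jh+F_0\Big)\Big)-\partial_t\Box^{-1}\Big(e^{\alpha t/2}\widetilde\chi\sum_j\iota_j\widetilde F_j\Big).
\]
Here $k^0$ and the sources are switched on at $t_0$, and $k^0$ is the free wave with data $e^{\alpha t_0/2}\widetilde\chi\,(h,\partial_\alpha h+\sum_j\iota_j\widetilde F_j)(t_0)$. By Lemma~\ref{lem:reg} these data belong to $\dot H^{1/2}\times\dot H^{-1/2}$, so $k^0/r\in L^2_{t,x}$ by \eqref{kato}. The region $\Omega$ contains the backward light cone of each of its points. Hence $k=e^{\alpha t/2}h$ in $\Omega$, by \eqref{heq} and finite speed of propagation.

We have $\|r(1-1_\Omega)V_jk\|_{L^2}\lesssim y_j^2\|k/r\|_{L^2}$. The orthogonality condition on $h$ gives $\lambda_j^{-2}|\la k,Q_j\ra|\lesssim y_j^{p-2}\|k/r\|_{L^2}$. We apply Proposition~\ref{prop:lin}, estimate $\phi$ by the boundedness of $K$, Lemma~\ref{lem:free}(i) and \eqref{src}, and absorb these two small terms. For every $t'\in(t_0,T)$ this gives
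\[
\int_{t_0}^{t'}\|h/r\|^2dt\lesssim C_0+\int_{t_0}^{t'}\tau^{-2}(S+\eps|b|^2+\eps X)\,dt+\sum_j\int_{\max(t_0,\,t'-R\lambda_j(t'))}^{t'}\tau^{-2}Y_j\,dt,
\]
where $Y_j=y_j^{-2}\|h\|^2_{L^2(r\le R\lambda_j)}$. Since $Y_j\lesssim\min(X,\eps y_j^{-2})$, we have $y_jY_j\lesssim\eps\min(X,\sqrt X)$.

Integrate in $t'$ against the positive measure $-d\varpi$. A given time $t$ occurs in the last integral only when $t\le t'\le t+2R\lambda_j(t)$. By \eqref{weight}, the last sum contributes at most a multiple of
\[
\sum_j\int y_jY_j\big(\Theta+\sqrt{\Theta\Theta_1}\big)ds\lesssim\eps\int(\Theta X+\Theta_1)\,ds .
\]
Let $E_0=\int\Theta(S+\eps|b|^2+\eps X)\,ds+C_0e^{-s_*/2}+\int\Theta_1ds$. We have proved
\begin{equation}\label{hest}
\int\varpi\|h/r\|^2dt\lesssim E_0 .
\end{equation}

\medskip\noindent
\textbf{Step 2. The position remainder.}
Take the functions $\varphi_l$ of Lemma~\ref{lem:coer} with $\delta=1/(4N)$. Let $\varphi_{l,j}=\lambda_j^{-D/2}\varphi_l(r/\lambda_j)$, $L_j=-\Delta-V_j$, $\chi_1=\chi(r/(100\tau))$ and
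\[
\cM g=\chi_1^2\frac g{r^2}+\sum_{j,l}\la g,L_j\varphi_{l,j}\ra\varphi_{l,j},\qquad O=\int_{25\tau<r<100\tau}\frac{g^2}{r^4}\,dx .
\]
Then $\|\cM g\|\lesssim\|g/r^2\|$. We use $\Delta r^{-2}=-2(D-4)r^{-4}$, Lemma~\ref{lem:coer} for $\chi_1g$ at each scale, and the fact that $r^2V_i=o(1)$ on the support of $\varphi_{l,j}$ for $i\ne j$. This yields
\[
\Big\la-\Delta g-\sum_jV_jg,\cM g\Big\ra\ge c\big(\|\chi_1\nabla g/r\|^2+\|g/r^2\|^2\big)-CO .
\]
By \eqref{gt} and \eqref{m1},
\begin{equation}\label{gtH}
\|g_t/r\|\lesssim\|h/r\|+\eps\|g/r^2\| .
\end{equation}
Since $\lambda_j'=o(1)$, it follows that $|\la h,\partial_t(\cM g)\ra|\lesssim\|h/r\|(\|h/r\|+\|g/r^2\|)$. The terms of \eqref{ht} other than $\Delta g+\sum_jV_jg$ have norm $\lesssim\tau^{-1}(\sqrt S+\eps|b|+\eps\sqrt X)$, by \eqref{NL} and \eqref{m2}. Therefore
\[
c\big(\|\chi_1\nabla g/r\|^2+\|g/r^2\|^2\big)\le-\frac d{dt}\la h,\cM g\ra+C\big(\|h/r\|^2+O+\tau^{-2}(S+\eps|b|^2)\big).
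\]
Multiply by $\varpi$ and integrate by parts, using
\[
|\la h,\cM g\ra|\lesssim\|h/r\|\,\|g/r\|\lesssim\|h/r\|\min(1,\tau\|g/r^2\|).
\]
The term with $\varpi'$ is bounded by a multiple of $\int\varpi\|h/r\|(\|h/r\|+\|g/r^2\|)\,dt+\int\Theta_1ds$. With \eqref{hest} we obtain
\begin{equation}\label{gest}
\int\varpi\big(\|\chi_1\nabla g/r\|^2+\|g/r^2\|^2\big)dt\lesssim E_0+\int\varpi\,O\,dt .
\end{equation}

\medskip\noindent
\textbf{Step 3. The outer annulus.}
Fix a large $\ell$ and a point $x$ with $\ell r\le T-t_0$. For $r/100<\tau<r/25$, compare $g(t,x)$ with its average over the earlier times $r/25<\tau<\ell r$. Since $\varpi$ is nonincreasing,
\[
\int_{\frac r{100}<\tau<\frac r{25}}\varpi g^2dt\lesssim\frac1\ell\int_{\frac r{25}<\tau<\ell r}\varpi g^2dt+\ell r^2\int_{\frac r{100}<\tau<\ell r}\varpi g_t^2\,dt .
\]
Divide by $r^4$ and integrate in $x$. The points with $\ell r>T-t_0$ enter $O$ only on a compact time interval, and they contribute at most $C_0\varpi(t_0)$. By \eqref{gtH} and \eqref{hest},
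\[
\int\varpi\,O\,dt\lesssim\frac1\ell\int\varpi\|g/r^2\|^2dt+\ell E_0 .
\]
We insert this in \eqref{gest}, fix $\ell$ large, and then take $s_0$ large to absorb the term $\eps X$ in $E_0$.
\end{proof}

\subsection{Corrected scales}
The error $\sqrt X$ in \eqref{m1} and \eqref{m3} is too large to identify the rates. We remove it by testing against an exact solution of the equation linearized at $U_j^+$.

\begin{lemma}\label{lem:corr}
Assume that $b_j\to0$ and $z_j\to0$ for all $j$. Then there are $C^1$ functions $\tilde y_j=(1+o(1))y_j$ such that
\[
\frac d{ds}\log\tilde y_j=-(\sigma_j+o(1))z_j+O(\mathfrak e),\qquad \mathfrak e=X+|b|^2+z^2+S+y_1^{p-2}\sqrt X+e^{-s}.
\]
\end{lemma}
\begin{proof}
Let $P_j=\partial_0U_j^+$, so that $(\partial_0^2-\Delta)P_j=f'(U_j^+)P_j$ for $r<\tau$. Write $\chi=\chi(r/\tau)$ and $\tilde h=u_t-\partial_0\cU=h+\tau^{-1}\sum_i\iota_ib_i\Gamma_i$, and define
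\[
w_j=\la\tilde h,\chi P_j\ra-\la g,\chi\partial_0P_j\ra .
\]
This quantity is scale invariant. At $\tau=1$ we have $|P_j-Q_j|\lesssim r^2W_j$ on the support of $\chi$, and $\|r^2W_j\|\lesssim y_j^{9/4}$. Using $\la h,\chi Q_j\ra=0$ and $\|rW_j\|\lesssim y_j^2$, we obtain
\begin{equation}\label{wsize}
y_j^{-2}|w_j|\lesssim|b|+y_j^{1/4}\|h\|+\min(\|g/r\|,\sqrt X).
\end{equation}
So $y_j^{-2}w_j$ is both $o(1)$ and $O(|b|+\sqrt X)$. At $\tau=1$,
\[
g_t=\tilde h-\sum_i\iota_i\frac{\dot y_i}{y_i}\Gamma_i,\qquad \tilde h_t=\Delta g+f(u)-f(\cU)+\cI-\alpha e^{-s}u_t-\sum_i\iota_i\frac{\dot y_i}{y_i}\partial_0\Gamma_i .
\]
When we differentiate $w_j$, the two terms $\la\tilde h,\chi\partial_0P_j\ra$ cancel. The equation for $P_j$ then gives
\[
\begin{aligned}
\dot w_j={}&\sum_i\iota_i\frac{\dot y_i}{y_i}\Omega_{ij}+\la\cI,\chi P_j\ra+\la f(u)-f(\cU)-f'(U_j^+)g,\chi P_j\ra-\alpha e^{-s}\la u_t,\chi P_j\ra\\
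&+\frac{\dot y_j}{y_j}\big(\la\tilde h,\chi\,y\partial_yP_j\ra-\la g,\chi\,y\partial_y\partial_0P_j\ra\big)\\
&+\la g,[\Delta,\chi]P_j\ra+\la\tilde h,\chi_tP_j\ra-\la g,\chi_t\partial_0P_j\ra,
\end{aligned}
\]
where $\Omega_{ij}=\la\Gamma_i,\chi\partial_0P_j\ra-\la\partial_0\Gamma_i,\chi P_j\ra$.

Divide by $y_j^2$. The last line is $O(y_j^{p-2}(\sqrt X+|b|y_1^p))=O(\mathfrak e)$, since $y_1^{2p-2}\simeq z_1$. The second line is $O(|b|^2+X)$ by \eqref{m1}. The damping term is $O(e^{-s}(1+\sqrt X))$. The nonlinear term is $o(z_j)+O(\mathfrak e)$ by \eqref{quad}, and the term with $\cI$ is given by Lemma~\ref{lem:int}(iii). For $i\ne j$ we have $|\Omega_{ij}|\lesssim y_j^2z$, so these terms are $O(z(|b|+\sqrt X))=O(\mathfrak e)$.

Finally, $\Omega_{jj}$ is a function of $y_j$ alone. By homogeneity $\partial_0P_j=(\Lambda+1)P_j$, so \eqref{U1} and \eqref{U3} give
\[
\Omega_{jj}=-\la Q_j,(\Lambda+1)Q_j\ra+\la\Lambda Q_j,Q_j\ra+O(y_j^4)=-qy_j^2\kappa(y_j),\qquad \kappa(y)=1+O(y^2).
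\]
Define
\[
\log\tilde y_j=\log y_j+\int_0^{y_j}\frac{\kappa(y)-1}y\,dy+\frac{\iota_jw_j}{qy_j^2}.
\]
Differentiating the factor $y_j^{-2}$ in the last term produces $O(|b|^2+X)$, by \eqref{m1} and \eqref{wsize}. The lemma follows.
\end{proof}

\section{From soliton resolution to the universal law}
\subsection{The slow regime}
So far we have no bound on $b_j$ or $z_j$. We first prove one, and then show that both tend to zero.

\begin{lemma}\label{lem:bdd}
The functions $b_j$ and $z_j$ are bounded, and $\int_s^{s+1}X\to0$ as $s\to\infty$.
\end{lemma}
\begin{proof}
Let $M=\sum_j(b_j^2+z_j)$. We construct a function $\Phi$ with
\begin{equation}\label{ric}
|\Phi|\lesssim\sqrt M,\qquad \dot\Phi\ge cM-C(1+X)
\end{equation}
for large $s$. If $j=1$ or $\sigma_j=-1$, let $\Phi_j=-b_j$. Since $z_1=o(1)$, \eqref{m3} gives $\dot\Phi_j\ge b_j^2+z_j-C(1+|b_j|+|e_j|)$.

Suppose that $j\ge2$ and $\sigma_j=1$. Write $\beta=b_j$ and $k=\sqrt{z_j}$. By \eqref{m1} and \eqref{m3},
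\[
\dot\beta=k^2-\beta^2+O(|\beta|+|e_j|),\qquad \dot k=\tfrac{p-2}2k\beta+O\big(k(|b_{j-1}|+\sqrt X)\big).
\]
Consider $\Psi=k^2\beta/(k^2+\frac p2\beta^2)$, which is Lipschitz and homogeneous of degree one. With $v=\beta/k$, its derivative along the vector field $(k^2-\beta^2,\frac{p-2}2k\beta)$ is
\[
k^2\bigg(\frac{\frac{p-2}2v^2}{1+\frac p2v^2}+\frac{(1-\frac p2v^2)^2}{(1+\frac p2v^2)^2}\bigg)\ge ck^2 .
\]
The derivative of $-\beta$ along this field is $\beta^2-k^2$. Hence $\Phi_j=-b_j+C\Psi$, with $C$ large, satisfies
\[
\dot\Phi_j\ge\tfrac12(b_j^2+z_j)-C'(1+|e_j|+b_{j-1}^2+X).
\]
For every $\eps>0$ and large $s$ we have $|e_j|\le\eps M+C_\eps(1+X)$. So $\Phi=\sum_j\delta^j\Phi_j$ satisfies \eqref{ric} if $\delta$ is small.

Multiply \eqref{ric} by $\Theta$ and integrate. Since $|\dot\Theta|\sqrt M\le\eps\Theta M+C_\eps(\Theta+\Theta_1)$,
\[
\int\Theta M\lesssim1+C_0e^{-s_*/2}+\int\Theta X .
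\]
We have $S\le o(1)M+e^{-2s}$, so Proposition~\ref{prop:st} allows us to absorb $\int\Theta X$. Letting $s_1\to\infty$, we find
\[
\int_{s_0}^\infty e^{-|s-s_*|/2}M\,ds\lesssim1+C_0e^{-s_*/2},\qquad \int_{s_0}^\infty e^{-|s-s_*|/2}X\,ds\lesssim\eps+C_0e^{-s_*/2},
\]
where $\eps$ is arbitrarily small if $s_0$ is large. This proves the assertion on $X$. By \eqref{m1} and \eqref{m3}, the variations of $b_j$ and $\log z_j$ on unit intervals are bounded. Since the averages of $M$ on such intervals are bounded, so are $b_j$ and $z_j$.
\end{proof}

\begin{lemma}\label{lem:slow}
For all $j$ we have $b_j\to0$ and $z_j\to0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:bdd}, the errors in \eqref{m1} and \eqref{m3} tend to zero in $L^1(s,s+1)$. We know that $z_1\to0$, and we argue by induction on $j$.

Let $j\ge2$ and suppose that $b_{j-1}\to0$. Along any sequence of times tending to infinity, a subsequence of the translates of $(b_j,z_j)$ converges locally uniformly to a bounded solution, defined on all of $\R$, of
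\[
\dot\beta=\beta-\beta^2+\sigma_j\zeta,\qquad \dot\zeta=(p-2)\beta\zeta .
\]
Then $Y=\zeta^{1/(p-2)}$ solves $\ddot Y-\dot Y=\sigma_jY^{p-1}$. The bounded quantity $\frac12\dot Y^2-\frac{\sigma_j}pY^p$ has derivative $\dot Y^2$. Hence $(Y,\dot Y)$ tends at both $\pm\infty$ to the only equilibrium $(0,0)$. The monotone quantity then vanishes identically, and $Y\equiv0$. Thus $z_j\to0$.

For any $j$ with $z_j\to0$, the limit equation is $\dot\beta=\beta-\beta^2$. Its bounded solutions on $\R$ take values in $[0,1]$, and the equilibrium $1$ attracts $(0,\infty)$. So either $b_j\to0$ or $b_j\to1$. In the second case \eqref{m1} gives $y_j\to\infty$, which contradicts \eqref{res}.
\end{proof}

By \eqref{m1} and the last two lemmas, the $z_j$ vary slowly. More precisely, for every $\delta>0$ and all large $s,s'$,
\begin{equation}\label{slow}
|\log z_j(s)-\log z_j(s')|\le\delta(1+|s-s'|).
\end{equation}
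The same inequality holds for $z$. In particular $e^{-cs}=o(z^k)$ for all $c,k>0$.

\begin{prop}\label{prop:rem}
Let $\nu=\min(1,\frac2{p-1})$ and $\delta_0=\frac12(\nu-\frac1{p-1})>0$. For large $s$,
\[
\int_s^{s+1}(X+X'+|b|^2)\lesssim z(s)^{1+\nu},\qquad \int_s^{s+1}\mathfrak e\lesssim z(s)^{1+\delta_0}.
\]
\end{prop}
\begin{proof}
Since $z_1\simeq y_1^{2p-2}$, we have $\mu_1\simeq y_1^2\lesssim z^{1/(p-1)}$. For $j\ge2$ we have $\mu_j^{p-2}\simeq z_jy_{j-1}^2\lesssim z^{p/(p-1)}$. Thus all the $\mu_j$ are $O(z^{1/(p-1)})$, and $S+z^2\lesssim z^{1+\nu}$.

By \eqref{m3} and Lemma~\ref{lem:slow},
\[
\dot b_j=b_j+O\big(o(1)|b|+z+X+\sqrt X+e^{-s}\big).
\]
Multiply by $e^{-|s-s_*|/2}b_j$, sum over $j$ and integrate over $[s_0,\infty)$. After an integration by parts, the left side is at most $\frac14\int e^{-|s-s_*|/2}\sum_jb_j^2+Ce^{-(s_*-s_0)/2}$. Therefore
\[
\int_{s_0}^\infty e^{-|s-s_*|/2}|b|^2\,ds\lesssim C_0e^{-s_*/2}+\int_{s_0}^\infty e^{-|s-s_*|/2}(X+z^2)\,ds .
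\]
Combine this with Proposition~\ref{prop:st}, where $s_1\to\infty$ and $\eps$ is small. By \eqref{slow},
\[
\int_{s_0}^\infty e^{-|s-s_*|/2}(X+X'+|b|^2)\,ds\lesssim C_0e^{-s_*/2}+z(s_*)^{1+\nu}\lesssim z(s_*)^{1+\nu}
\]
for large $s_*$. This is the first estimate. For the second, the only remaining term is
\[
\int_s^{s+1}y_1^{p-2}\sqrt X\lesssim z(s)^{\frac{p-2}{2p-2}+\frac{1+\nu}2}=z(s)^{1+\delta_0}.\qedhere
\]
\end{proof}

\subsection{Signs and scales}
\begin{proof}[Proof of Theorem~\ref{main}]
We first show that $\mathfrak e$ is integrable. Let $\tilde z_j=(1+o(1))z_j$ be formed with the corrected scales, and put $z_0=0$. Recall that $z_1=\omega^2(\gamma/4)^py_1^{2p-2}$ and $\sigma_1=1$. By Lemma~\ref{lem:corr},
\[
-\sigma_j\frac d{ds}\log\tilde z_j\ge cz_j-C(z_{j-1}+\mathfrak e).
\]
With Young's inequality this gives
\[
-\sigma_j\frac d{ds}\tilde z_j^{\,\delta_0}\ge c'z_j^{1+\delta_0}-C'z_{j-1}^{1+\delta_0}-C'z^{\delta_0}\mathfrak e .
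\]
Integrate, use induction on $j$, and apply Proposition~\ref{prop:rem} and \eqref{slow}. We obtain
\[
\int_{s_0}^{s_1}z^{1+\delta_0}\lesssim1+\int_{s_0}^{s_1}z^{\delta_0}\mathfrak e\lesssim1+\int_{s_0}^{s_1}z^{1+2\delta_0},
\]
uniformly in $s_1$. Since $z\to0$, both $z^{1+\delta_0}$ and $\mathfrak e$ are integrable on $[s_0,\infty)$.

We can therefore remove the term $O(\mathfrak e)$ in Lemma~\ref{lem:corr} by multiplying $\tilde y_j$ by a factor that tends to $1$. This gives functions $\hat y_j=(1+o(1))y_j$ with
\[
\frac d{ds}\log\hat y_j=-(\sigma_j+o(1))z_j .
\]
For $j=1$ this reads
\[
\frac d{ds}\hat y_1^{\,2-2p}=(2p-2)\,\omega^2(\gamma/4)^p+o(1).
\]
Since $2p-2=D-4$, we conclude that $y_1=(c_1+o(1))s^{-a_1}$.

Let $j\ge2$ and suppose that $y_{j-1}=(c_{j-1}+o(1))s^{-a_{j-1}}$. Then
\[
\frac d{ds}\hat y_j^{\,2-p}=(p-2)(\sigma_j+o(1))\,\omega^2c_{j-1}^{-p}\,s^{pa_{j-1}} .
\]
The function $\hat y_j^{\,2-p}$ is positive, so $\sigma_j=1$. The exponents satisfy $(p-2)a_j=1+pa_{j-1}$, and integration gives
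\[
y_j^{2-p}=(1+o(1))\frac{\omega^2}{a_jc_{j-1}^p}\,s^{(p-2)a_j}.
\]
Hence $y_j=(c_j+o(1))s^{-a_j}$. Since $\lambda_j=(T-t)y_j$ and $s=|\log(T-t)|$, the theorem is proved.
\end{proof}

\subsection{The radiation term}
\begin{proof}[Proof of Theorem~\ref{rad}]
Here $o(1)$ refers to the limit $R\to0$. By Theorem~\ref{main} we have $z\simeq1/s$. For $\tau\simeq R$,
\[
(\gamma y_1/2)^p=(1+o(1))m(R),\qquad m(R)^2\simeq z^{1+\frac1{p-1}} .
\]
Since $\nu>1/(p-1)$, Proposition~\ref{prop:rem} provides a time $t_R$ with $T-t_R\in[R/8,R/4]$ at which $X+X'=o(m(R)^2)$.

Put $w=u-\iota_1m(R)\cV$ and
\[
e(t)=\|(w,w_t)(t)\|_{\cE(R-\tau,\,2R+\tau)},\qquad t_R\le t<T .
\]
At time $t_R$ this annulus lies in $\{\tau\le r\le25\tau\}$. On it we use \eqref{U2}, together with $y_j=o(y_1)$ for $j\ge2$, $b_j=o(1)$ and the bound on $X+X'$. This gives $e(t_R)=o(m(R))$.

In the region $R-\tau\le r\le2R+\tau$, $t_R\le t<T$, we have $\Box w=f(u)-\alpha u_t$. We also have $r^p|u|=o(1)$ there, by \eqref{res} and the radial Sobolev inequality. Hence the $L^2$ norm of $\Box w$ on each time slice is $o(1)R^{-1}(e(t)+m(R))$. The lateral boundary is characteristic, and the time interval has length at most $R/4$. So the local energy inequality, with the term $w^2/r^2$ controlled by integrating $w_t$, gives
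\[
\sup_te(t)\lesssim e(t_R)+o(1)\big(\sup_te(t)+m(R)\big).
\]
Thus $\sup_te(t)=o(m(R))$. By \eqref{res}, $(u,u_t)(t)\to\boldsymbol u^*$ in $\cE(R,2R)$ as $t\to T$. The theorem now follows from \eqref{VT}.
\end{proof}

\end{document}
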